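\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[defin]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\fmod}{mod}

\begin{document}
\title{\textsc{Reconstruction Algebras for Graded Threefold Singularities}}
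\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a normal graded threefold singularity over a rational surface, with a non-zero element of degree one. We prove that some equivariant projective resolution of $\Spec R$ has a tilting bundle if and only if $R$ has rational singularities and all its branch curves are rational. This gives three-dimensional reconstruction algebras, in particular for $\C^3/G$ for all but finitely many primitive finite groups $G\leq GL(3,\C)$.
\end{abstract}
\maketitle

\section{Introduction}
A resolution of singularities can sometimes be replaced by a single non-commutative ring. For cyclic quotient surface singularities Wemyss \cite{W1} showed that this needs no Gorenstein hypothesis. His reconstruction algebra has the singularity as its centre, has the minimal resolution as a moduli space, and is derived equivalent to that resolution. The same is true for all finite subgroups of $GL(2,\C)$ \cite{W2}. Behind these results lies a globally generated tilting bundle, which exists by a theorem of Van den Bergh \cite{VdB} because the fibres of the resolution are curves.

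In dimension three the fibres can be surfaces, and much less is known. Crepant resolutions have tilting bundles for subgroups of $SL(3,\C)$ \cite{BKR}, and Gorenstein toric threefolds are also understood (see \cite{SVdB} and its references). Without the Gorenstein condition, Toda and Uehara \cite{TU} construct a tilting bundle when there is an ample globally generated line bundle $L$ with $H^2(L^{-1})=0$, which is a strong restriction on the fibre. For subgroups of $GL(3,\C)$ there are semiorthogonal decompositions \cite{Kaw} and combinatorial correspondences \cite{ISS}, but these do not identify the derived category of a resolution with that of an algebra.

Here we settle the existence question for a large class of threefolds with a $\C^*$-action. Let $R=\bigoplus_{k\geq0}R_k$ be a finitely generated normal domain of dimension three with $R_0=\C$. Call an irreducible curve in $\Proj R$ a \emph{branch curve} if the $\C^*$-orbits which it parametrises have non-trivial stabiliser.

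\begin{thm}\label{main}
Suppose that $R_1\neq0$ and that the surface $\Proj R$ is rational. The following are equivalent.
\begin{enumerate}
\item Some $\C^*$-equivariant projective resolution of $\Spec R$ has a tilting bundle.
\item Some $\C^*$-equivariant projective resolution $X$ has a globally generated tilting bundle $T$ with $\OO_X$ as a summand.
\item $R$ has rational singularities and every branch curve is rational.
\end{enumerate}
\end{thm}

The singularity need not be isolated, $\Q$-Gorenstein or toric. We call $A=\End_X(T)$ a \emph{reconstruction algebra} of $R$, because it
\begin{itemize}
\item is the endomorphism ring of a torsion-free $R$-module, has centre $R$, and is derived equivalent to $X$ (Proposition~\ref{algebra});
\item recovers $X$ as a connected component of a moduli space of finite dimensional modules (Theorem~\ref{moduli});
\item has global dimension at most five (Theorem~\ref{gldim}).
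\end{itemize}
The theorem applies to $\C^3/G$ whenever $G$ has an invariant whose degree is the number of scalars in $G$. This holds for all but finitely many groups with any given image in $PGL(3,\C)$ (Corollary~\ref{quotient}).

The result falls short of a full McKay correspondence for $GL(3,\C)$ in two ways. We have not removed the hypothesis $R_1\neq0$, so some groups are not covered. Also, $X$ is in general not minimal, and $A$ depends on choices.

The proof reaches $X$ through a tower of singular threefolds, and keeps a tilting bundle on each of them. The first is a Seifert line bundle over a surface. Its analogue over a curve was used by Iyama and Wemyss \cite{IW}. Later steps follow the Fujiki--Oka algorithm \cite{Fuj,SS}, whose exceptional divisors are singular weighted projective planes. On these we use the reflexive generators of Karmazyn, Kuznetsov and Shinder \cite{KKS}. The passage from one level to the next is a form of silting reduction \cite{IY}. It is related to the truncation in \cite{TU}, and to Bakhtary's extension of tilting bundles across smooth blow-ups \cite{Bak}, but we cannot assume that the varieties are smooth.

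The paper is arranged as follows. Section 2 constructs the tower, and Section 3 the tilting bundles for its individual steps. Section 4 glues them and proves (3)$\Rightarrow$(2). Section 5 treats the algebra and its moduli space. Section 6 bounds the global dimension and proves (1)$\Rightarrow$(3). The implication (2)$\Rightarrow$(1) is trivial.

We work over $\C$, and write $\Hom^i(F,G)=\Hom(F,G[i])$.

\section{The Resolution}
In Sections 2--4 we assume that $R$ satisfies the hypotheses and condition (3) of Theorem~\ref{main}.

By Demazure \cite{Dem} there is an ample $\Q$-divisor $D_0$ on $S_0=\Proj R$ with $R_k=H^0(S_0,\OO(\lfloor kD_0\rfloor))$. The denominator of the coefficient of a curve in $D_0$ is the order of the generic stabiliser over that curve. Thus the branch curves are the components of the fractional part of $D_0$.

The rings $(R_g)_0$, for $g$ homogeneous, are direct summands of localisations of $R$. So $S_0$ has rational singularities \cite{Bou}, and all exceptional curves over it are rational. Choose a projective resolution $S\to S_0$, let $D$ be the pullback of $D_0$, and choose a simple normal crossing divisor $\sum C_i$ containing the fractional part of $D$. We can arrange that
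\begin{itemize}
\item every $C_i$ is isomorphic to $\PP^1$;
\item $S$ has a birational morphism to $\PP^2$;
\item for each $i$, some line bundle on $S$ has degree one on $C_i$.
\end{itemize}
For the last condition, blow up a general point of each component and add the exceptional curves to the list. Put
\[
Y_0=\Spec_S\bigoplus_{k\geq0}\OO_S(\lfloor kD\rfloor).
\]
Then $H^0(\OO_{Y_0})=R$. For divisible $n$ the variety $Y_0$ is finite over the total space of $\OO(-nD)$, so the birational map $Y_0\to\Spec R$ is projective.

Near a node of $\sum C_i$, choose an affine open set $U$ and an \'etale map $(x_1,x_2)\colon U\to\A^2$ such that $x_1x_2$ cuts out $\sum C_i$ and only the node maps to the origin. Shrink $U$ so that, up to a principal divisor, $D=\sum_{i=1}^2\frac{p_i}{q_i}\{x_i=0\}$ in lowest terms. Then
\begin{equation}\label{chart}
Y_0|_U=U\times_{\A^2}U_\sigma ,
\end{equation}
where $U_\sigma$ is the affine toric variety whose cone is spanned by
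\[
v=(0,0,1),\qquad u_1=(q_1,0,p_1),\qquad u_2=(0,q_2,p_2).
\]
There are similar charts at the other points. Hence $Y_0$ is a toroidal embedding without self-intersection \cite{KKMS}. Its cone complex has a ray $v$ for the zero section, a cone $\langle v,u_i\rangle$ for each $C_i$, and a cone $\langle v,u_i,u_j\rangle$ for each node. In particular $Y_0$ has quotient singularities. Since $R$ has rational singularities,
\begin{equation}\label{vanish}
H^i(Y_0,\OO)=0\quad\text{for } i>0 .
\end{equation}
Star subdivisions of the cone complex give $\C^*$-equivariant projective birational morphisms $f$ between $\Q$-factorial varieties, with $\RR f_*\OO=\OO$.

Suppose that $\langle v,b,c\rangle$ is a cone of index $r$ whose face $\langle b,c\rangle$ is smooth. There are unique integers $0\leq\beta,\gamma<r$ for which
\[
w=\tfrac1r(v+\beta b+\gamma c)
\]
is a lattice point, and then $w,b,c$ is a basis of the lattice. We say that the cone has type $\frac1r(1,\beta,\gamma)$. If $r>1$ and $\gamma=0$, it is the product of the singular cone $\langle v,b\rangle$ with the ray $c$. The case $\beta=0$ is symmetric.

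We perform the following operations in order.
\begin{enumerate}
\item[(I)] At each node in turn, subdivide $\langle u_i,u_j\rangle$ into smooth cones and join the new rays to $v$.
\item[(II)] While there is a cone of type $\frac1r(1,\beta,\gamma)$ with $\beta,\gamma>0$, star subdivide it at $w$.
\item[(III)] While there is a cone $\langle v,b\rangle$ of index $r>1$, star subdivide at the lattice point $w=\frac1r(v+\beta b)$, where $0<\beta<r$.
\end{enumerate}

\begin{lemma}\label{tower}
This process ends with a smooth variety $X$. The centre of each step of type \textnormal{(III)} is a curve $B\cong\PP^1$, along which the threefold is \'etale locally $U_{\langle v,b\rangle}\times\A^1$. Some line bundle on a neighbourhood of $B$ has degree one on $B$.
\end{lemma}
\begin{proof}
After (I), the face opposite $v$ in each three-dimensional cone is smooth. A step of type (II) replaces a cone of index $r$ by the smooth cone $\langle w,b,c\rangle$ and the cones $\langle v,w,c\rangle$ and $\langle v,b,w\rangle$. The last two have indices $\beta,\gamma<r$, and again have smooth faces opposite $v$. So (II) terminates.

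Every singular three-dimensional cone is now the product of a cone $\langle v,b\rangle$ with a ray. Steps of type (III) preserve this property, and replace the index $r$ by $\beta<r$. So (III) terminates, and the result is smooth.

The product structure shows that $B$ is smooth, and gives the local description along it. If $b$ lies in some $\langle v,u_i\rangle$, then $B$ maps isomorphically to $C_i$, and we pull back the line bundle from $S$. Otherwise $B$ is a complete toric curve over a node. In that case choose a cone $\langle v,b,c\rangle$. The divisor of $c$ is Cartier near $B$ and has degree one on it.
\end{proof}

\begin{example}
A cone of type $\frac17(1,2,3)$ is divided by (II) into a smooth cone and cones of types $\frac12(1,1,1)$ and $\frac13(1,2,2)$. One more step resolves the first of these. The second gives cones of types $\frac12(1,1,0)$ and $\frac12(1,0,1)$. They share a singular face, which (III) removes.
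\end{example}

\section{Special Tilting Bundles}
\begin{defin}
Let $Y$ be projective over an affine variety. A vector bundle $T$ on $Y$ is \emph{tilting} if $\Ext^i(T,T)=0$ for $i>0$ and $T$ generates $D(\mathrm{Qcoh}\,Y)$. We call it \emph{special} if moreover it is globally generated and has $\OO_Y$ as a direct summand.
\end{defin}
For a tilting bundle, $\RR\Hom(T,-)$ is an equivalence from $D^-(\coh Y)$ to $D^-(\fmod\End T)$, and it restricts to the bounded categories \cite[Lemma 3.3]{TU}. Generation is equivalent to generating the perfect complexes as a thick subcategory, so $T^\vee$ is tilting too.

We use Van den Bergh's theorem in the following form \cite[\S3.2]{VdB}. Let $f\colon W'\to W$ be projective with $W$ affine, $\RR f_*\OO=\OO$, and fibres of dimension at most one. Then $W'$ has a special tilting bundle which is an extension of a line bundle by a trivial bundle.

The next lemma is the only place where the hypothesis $R_1\neq0$ enters the construction.

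\begin{lemma}\label{seifert}
Let $E$ be a projective surface with a special tilting bundle $T$. Let $Y$ be projective over an affine variety, with $H^1(\OO_Y)=0$. Suppose that $\pi\colon Y\to E$ is affine and $\pi_*\OO_Y=\bigoplus_k\mathcal{A}_k$, where each $\mathcal{A}_k$ is coherent, torsion-free of rank one, and has a non-zero section. Then $Y$ has a special tilting bundle which is an extension of $\pi^*T$ by a trivial bundle.
\end{lemma}
\begin{proof}
Since $\pi$ is affine, coherent cohomology on $Y$ vanishes above degree two. Let $G$ be a bundle on $E$. A non-zero section of $\mathcal{A}_k$ gives an injection $G\to G\otimes\mathcal{A}_k$ whose cokernel has support of dimension at most one. Therefore
\begin{equation}\label{top}
H^2(E,G)=0\quad\Longrightarrow\quad H^2(Y,\pi^*G)=0 .
\end{equation}
Generators of the $H^0(\OO_Y)$-module $\Ext^1(\pi^*T,\OO)$ define an extension
\[
0\to\OO^{\oplus n}\to\M\to\pi^*T\to0 .
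\]
As $H^1(\OO_Y)=0$, we have $\Ext^1(\M,\OO)=0$, and all sections of $\pi^*T$ lift to $\M$. Thus $\M$ is globally generated and has $\OO$ as a summand. Since $\OO_E$ is a summand of $T$, (\ref{top}) shows that $\Ext^2(\M,\pi^*G)=0$ whenever $\Ext^2(T,G)=0$. Taking $G=T$ and $G=\OO_E$ gives $\Ext^2(\M,\M)=0$.

Now use global generation to write $0\to K\to\OO_E^{\oplus m}\to T\to0$. We have $\Ext^2(T,K)=0$, because $\Ext^1(T,T)=\Ext^2(T,\OO_E)=0$. So both outer terms of
\[
\Ext^1(\M,\OO)^{\oplus m}\to\Ext^1(\M,\pi^*T)\to\Ext^2(\M,\pi^*K)
\]
vanish, and hence $\Ext^1(\M,\M)=0$. Finally $\pi^*T$ generates, since $\pi$ is affine, and it lies in the thick subcategory generated by $\M$.
\end{proof}

To apply this to a step of type (II), we need a special tilting bundle on its exceptional surface. The three sheaves in the following proof come from the construction in \cite{KKS}.

\begin{lemma}\label{plane}
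Let $E$ be a complete toric surface with three rays and a smooth torus-fixed point. Then $E$ has a special tilting bundle, and $K_0(E)\otimes\Q$ is spanned by line bundles.
\end{lemma}
\begin{proof}
Name the invariant curves $D_1,D_2,D_3$ so that $E$ is smooth at $D_1\cap D_3$. Put
\[
\Sigma_0=\OO_E,\qquad \Sigma_1=\OO_E(-D_1)[1],\qquad \Sigma_2=\OO_E(-D_1-D_2)[2].
\]

\emph{Step 1: a heart.} The ideal sheaves of $D_1$, $D_2$ and $D_1\cup D_2$ have no cohomology. The Cohen--Macaulay sheaf $\OO(-D_1)$ is invertible along $D_3$, and $\OO(-D_1-D_2)$ is the dualising sheaf away from $D_3$. Hence
\[
\RR\mathcal{H}om(\OO(-D_1),\OO(-D_1-D_2))=\OO(-D_2).
\]
It follows that $\Hom^*(\Sigma_i,\Sigma_j)=0$ for $i<j$. For $i>j$ the shifts give $\Hom^{\leq0}(\Sigma_i,\Sigma_j)=0$, and $\Hom^{\leq0}(\Sigma_i,\Sigma_i)=\C$.

Thus the $\Sigma_i$ form a simple-minded collection. They are the simple objects of a finite length heart $\HH$ of a bounded $t$-structure on the thick subcategory $\mathcal{D}\subseteq D^b(\coh E)$ which they generate \cite{AlN,KY}.

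\emph{Step 2: the objects of $\mathcal{D}$.} Let $\rho\colon\widetilde E\to E$ be the minimal resolution. Number its invariant curves $\Gamma_1,\dots,\Gamma_l$ cyclically, with $\Gamma_1$ over $D_1$ and $\Gamma_l$ over $D_3$. The line bundles $L_j=\OO(-\Gamma_1-\dots-\Gamma_j)$, for $0\leq j<l$, generate $D^b(\coh\widetilde E)$ \cite{Hil}.

For $2\leq j<l$ we have $L_{j-1}/L_j=\OO_{\Gamma_j}(-1)$, which $\RR\rho_*$ kills if $\Gamma_j$ is exceptional. So each $\RR\rho_*L_j$ is one of $\OO$, $\OO(-D_1)$ and $\OO(-D_1-D_2)$, and all three occur. Hence $\mathcal{D}$ contains the image of $\RR\rho_*$. In particular it contains all perfect complexes and all skyscraper sheaves $\OO_x$.

We have $\Hom^{<0}(\Sigma_j,\OO_x)=0$ by degree, and $\Hom^{<0}(\OO_x,\Sigma_j)=0$ because the three sheaves have depth two. Thus $\OO_x\in\HH$.

\emph{Step 3: the bundles.} Let $I_i$ be the injective hull of $\Sigma_i$ in the ind-completion of $\HH$. The functor
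\[
F\mapsto\Hom(H^0_{\HH}(\RR\rho_*F),I_i)
\]
on $D^b(\coh\widetilde E)$ is cohomological of finite type, so it is representable \cite{BK}. By Serre duality its dual is $\Hom(\widetilde P_i,-)$ for some object $\widetilde P_i$.

By Step 2, $\Hom^*(\widetilde P_i,\OO_y)$ lies in degree zero for every point $y$, so $\widetilde P_i$ is a vector bundle. Also $\Hom^*(\widetilde P_i,\OO_\Gamma(-1))=0$ for every exceptional curve $\Gamma$. By \cite[Lemma 2.5]{KKS} this implies $\widetilde P_i=\rho^*P_i$ for a vector bundle $P_i$ on $E$. Adjunction gives
\begin{equation}\label{dual}
\Hom^n(P_i,\Sigma_j)=\begin{cases}\C&\text{if } i=j\text{ and } n=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
Only (\ref{dual}) is used below, so we may take $P_0=\OO_E$. Put $T=P_0\oplus P_1\oplus P_2$.

\emph{Step 4: $T$ is special tilting.} By (\ref{dual}), the functor $\RR\Hom(P_i,-)$ is $t$-exact on $\mathcal{D}$, and each $P_j$ lies in $\mathcal{D}^{\leq0}$. Hence $\Ext^{>0}(T,T)=0$.

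Let $F\neq0$ be a perfect complex. Let $H^n_{\HH}(F)$ be its top cohomology, and $\Sigma_j$ a simple quotient of this. By exactness there is a map $P_j[-n]\to F$ whose composite with $F\to\Sigma_j[-n]$ is non-zero. Replacing $F$ by the cone lowers the finite number $\sum_i\dim\Hom^*(F,\Sigma_i)$ by one. So every perfect complex is built from the $P_j$ by shifts and cones. Thus $T$ generates, and $K_0(E)$ has rank at most three. For an ample line bundle $L$, the classes of $\OO,L,L^{2}$ have independent Hilbert polynomials, so they span $K_0(E)\otimes\Q$.

Finally let $g\colon T\to\OO_x$ be non-zero. The image of $H^0_{\HH}(g)$ has a simple subobject. This must be $\Sigma_0$, since $\Hom(\Sigma_j,\OO_x)=0$ for $j>0$. By exactness of $\Hom(\OO_E,-)$, some section of $T$ is not killed by $g$. Hence $T$ is globally generated.
\end{proof}

\begin{cor}\label{pointstep}
Let $\sigma$ have type $\frac1r(1,\beta,\gamma)$ with $\beta,\gamma>0$, and let $U'\to U_\sigma$ be the star subdivision at $w$. Then $U'$ has a special tilting bundle whose class in $K_0(U')\otimes\Q$ is a linear combination of line bundles.
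\end{cor}
\begin{proof}
Let $E$ be the divisor of $w$. As $w,b,c$ is a basis, $E$ satisfies the hypothesis of Lemma~\ref{plane}. Projection along $w$ gives an affine morphism $\pi\colon U'\to E$. We have $\pi_*\OO=\bigoplus_{k\geq0}\mathcal{A}_k$, where $\mathcal{A}_k$ is the rank one sheaf spanned by the characters taking the value $k$ on $w$.

Define $m$ by $m(w)=1$ and $m(b)=m(c)=0$. Then $m(v)=r>0$, so $\chi^{km}$ is a global section of $\mathcal{A}_k$. Now apply Lemma~\ref{seifert}.
\end{proof}

\section{Tilting Bundles on the Resolution}
We now show how a tilting bundle defined only near the centre of a modification can be combined with one on the base.

\begin{prop}\label{glue}
Let $Y$ be projective over an affine variety, with a special tilting bundle $T$. Let $f\colon Y'\to Y$ be projective and birational, with $Y'$ normal and $\Q$-factorial, and $\RR f_*\OO=\OO$. Suppose that $f$ is an isomorphism outside a closed set $B\subset Y$ of dimension at most one. Let $W\supseteq B$ be open, and let $\M$ be a vector bundle on $W'=f^{-1}(W)$. Put
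\[
\mathcal{B}=\operatorname{coker}\big(f_*\M^\vee\otimes f_*\M\to f_*\cEnd(\M)\big),
\]
and assume the following.
\begin{enumerate}
\item[(a)] $f^*f_*\M\to\M$ is surjective, and $R^if_*\cEnd(\OO\oplus\M)=0$ for $i>0$.
\item[(b)] $H^1(W,\mathcal{B})=0$.
\item[(c)] If $F\in D(\mathrm{Qcoh}\,W')$ has $\RR f_*F=0$ and $\Hom^*(\M,F)=0$, then $F=0$.
\item[(d)] The class of $\M$ in $K_0(W')\otimes\Q$ is a linear combination of line bundles.
\end{enumerate}
Then $Y'$ has a special tilting bundle of the form $f^*T\oplus P$.
\end{prop}
\begin{proof}
Write $T'=f^*T$, so that $\Ext^{>0}(T',T')=0$.

\emph{Step 1: construction of $P$.} Let $L$ be a line bundle on $W'$. Some power $L^k$ extends to $Y'$, by $\Q$-factoriality. Since $[L]-1$ is nilpotent, $[L]=\exp(\frac1k\log[L^k])$ is a polynomial in $[L^k]$ with rational coefficients. So by (d), after replacing $\M$ by a direct sum of copies of itself, its class is restricted from $K_0(Y')$. A perfect complex on an open subscheme extends if its class does \cite[5.2.2]{TT}. Thus $\M$ is the restriction of a perfect complex $V$ on $Y'$.

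We modify $V$ using $T'$. Suppose that $n>0$ is maximal with $\Hom^n(T',V)\neq0$. Choose a map $T'^{\oplus a}[-n]\to V$ which is surjective on $\Hom^n(T',-)$, and take its cone. This kills $\Hom^n(T',-)$ and creates nothing in higher degree. After finitely many steps we reach $V_1$ with $\Hom^{>0}(T',V_1)=0$.

Dually, kill $\Hom^n(V_1,T')$ for $n>0$, from the top down, by taking cocones of maps to $T'^{\oplus a}[n]$. This preserves the first vanishing, because $\Ext^{n+i-1}(T',T')=0$ for $n,i>0$. We obtain a perfect complex $P$, which differs from $V$ by finitely many cones on shifts of $T'$, and satisfies
\begin{equation}\label{orth}
\Hom^{>0}(T',P)=0=\Hom^{>0}(P,T').
\end{equation}
By the tilting equivalence for $T$, the first equality says that $\RR f_*P$ is represented by a complex of finite sums of copies of $T$ in degrees $\leq0$. The second says the same of $\RR f_*(P^\vee)$, with $T^\vee$ in place of $T$.

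\emph{Step 2: $P$ is a globally generated bundle.} For a perfect complex $G$, define $\kappa(G)$ by the triangle
\begin{equation}\label{tri}
\LL f^*\RR f_*G\to G\to\kappa(G)\to .
\end{equation}
The functor $\kappa$ is the projection to $\ker\RR f_*$. It commutes with restriction to open subsets of $Y$, and $\Hom(F,\kappa G)=\Hom(\kappa F,\kappa G)$. It kills $T'$, so $\kappa(P)\cong\kappa(V)$.

Work over an affine open subset of $W$. Let $\mathcal{Z}$ be the class of perfect complexes $F$ with $H^{>0}(F)=H^{>0}(F^\vee)=0$. It contains $P$ by Step 1, and $\M$ by (a). Let $F,G\in\mathcal{Z}$. The first term of (\ref{tri}) is a complex of trivial bundles in degrees $\leq0$. Hence $\Hom^{>0}(F,\LL f^*\RR f_*G)=0$, and every map from $F$ to this complex factors through its term of degree zero. So
\[
\Hom(F,G)\to\Hom(\kappa F,\kappa G)
\]
is surjective, and each map in its kernel factors through a trivial bundle.

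Lift the isomorphism $\kappa(P)\cong\kappa(\M)$ and its inverse to maps $\alpha\colon P\to\M$ and $\alpha'\colon\M\to P$. Then $1-\alpha'\alpha$ factors through a trivial bundle, so $P$ is a summand of some $\M\oplus\OO^{\oplus n}$. Over $Y\setminus B$ the same argument applies with $\M=0$.

Thus $P$ is a vector bundle, and $f^*f_*P\to P$ is surjective. By Step 1, $f_*P$ is a quotient of a sum of copies of $T$. So $P$ is globally generated.

\emph{Step 3: $\Ext^{>0}(P,P)=0$.} By Step 1 and (\ref{orth}) we have $\Hom^{>0}(P,\LL f^*\RR f_*P)=0$. Moreover $\Hom^*(T',\kappa V)=0$, and $\kappa(V)$ is supported on $f^{-1}(B)$. Therefore, for $i>0$,
\[
\Ext^i(P,P)=\Hom^i(P,\kappa P)=\Hom^i(V,\kappa V)=H^i(W,\mathcal{Q}),
\]
where $\mathcal{Q}=\RR f_*(\M^\vee\otimes\kappa\M)$. By (a) and the projection formula there is a triangle
\[
f_*\M^\vee\otimes^{\LL}f_*\M\to f_*\cEnd(\M)\to\mathcal{Q}\to .
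\]
So the cohomology sheaves of $\mathcal{Q}$ lie in degrees $\leq0$, and the one in degree zero is $\mathcal{B}$. They are all supported on $B$. As $\dim B\leq1$, we get $H^i(W,\mathcal{Q})=0$ for $i\geq2$, and $H^1(W,\mathcal{Q})=H^1(W,\mathcal{B})=0$.

\emph{Step 4: generation.} Suppose that $\Hom^*(T'\oplus P,F)=0$. Then $\RR f_*F=0$, so $F$ is supported on $f^{-1}(B)$. Also $\Hom^*(\M,F|_{W'})=\Hom^*(V,F)=0$. Hence $F=0$ by (c).
\end{proof}

If $W$ is affine and $\M$ is a special tilting bundle on $W'$, then (a), (b) and (c) are automatic. This covers steps (I) and (II). Step (III) has a complete centre and needs a calculation.

\begin{lemma}\label{curvestep}
For each step $f\colon Y'\to Y$ of type \textnormal{(III)}, there are $W$ and $\M$ satisfying \textnormal{(a)--(d)}.
\end{lemma}
\begin{proof}
Let $B$ be the centre, and $D_b\subset Y'$ the divisor of $b$. Since $\langle w,b\rangle$ is smooth, $D_b$ is Cartier near $f^{-1}(B)$. By Lemma~\ref{tower} we can choose $W$ so that $L=\OO(D_b)$ is invertible on $W'$, and $W$ has a line bundle $N$ of degree one on $B$.

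We examine $L$ \'etale locally on $W$, and so may work on the toric surface transverse to $B$. Write a character $m$ as $(p,q)=(m(w),m(b))$, so that $m(v)=rp-\beta q$. The sections of $L^j$ are spanned by the characters with
\[
p\geq0,\qquad q\geq-j,\qquad rp\geq\beta q .
\]
The bundle $L$ is relatively ample, and is generated by $(0,0)$ and $(0,-1)$. This gives an exact sequence $0\to L^{-1}\to\OO^{\oplus2}\to L\to0$. Hence $R^1f_*L=0$. The twists of this sequence show that $\OO\oplus L$ generates locally over $W$. Every function on $D_b=\Spec\C[\chi^{(1,0)}]$ extends to the surface, so $R^1f_*L^{-1}=0$ as well.

Consider the ideal $J$ which is the image of $f_*L^{-1}\otimes f_*L\to\OO$. It contains every regular character with $q\geq1$. Since $\beta<r$, it also contains $(p,0)=(p,1)+(0,-1)$ for each $p\geq1$. It does not contain $1$, since all sections of $L^{-1}$ have $p\geq1$. So $J$ is the ideal of the reduced curve $B$.

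Put $\M=L\otimes f^*(\OO\oplus N)$. Conditions (a) and (d) hold. We have $\mathcal{B}=\cEnd(\OO_B\oplus\OO_B(1))$, which gives (b).

For (c), let $G=\RR f_*(L^{-1}\otimes F)$. Since $\RR f_*F=0$, local endomorphisms of $L$ which factor through $\OO$ act as zero on the cohomology sheaves of $G$. These are therefore $\OO_B$-modules. As $B$ is a curve, the hypercohomology spectral sequence degenerates, so each of them is right orthogonal to $\OO_B\oplus\OO_B(1)$. Thus $G=0$, and $F=0$ by local generation.
\end{proof}

\begin{thm}\label{exists}
The resolution $X$ of Lemma~\ref{tower} has a special tilting bundle. In particular \textnormal{(3)} implies \textnormal{(2)} in Theorem~\ref{main}.
\end{thm}
\begin{proof}
The bundle $\OO\oplus\OO(1)\oplus\OO(2)$ on $\PP^2$ is special tilting. Apply Proposition~\ref{glue} to each point blow-up in $S\to\PP^2$, with $W$ affine and $\M$ given by Van den Bergh's theorem. This gives a special tilting bundle on $S$. (Tilting bundles on rational surfaces were first constructed in \cite{HP}.)

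Since $R_1\neq0$, every sheaf $\OO_S(\lfloor kD\rfloor)$ with $k\geq0$ has a non-zero section. By (\ref{vanish}) and Lemma~\ref{seifert}, $Y_0$ has a special tilting bundle. We now climb the tower using Proposition~\ref{glue}.

For a step of type (I), let $B$ be the fibre over the node, and $W$ the affine chart (\ref{chart}). No new ray is interior to $\sigma$, so the fibres have dimension at most one. Van den Bergh's theorem supplies $\M$.

For a step of type (II) which subdivides a cone $\tau$, the centre is a point of the affine open set $W=U\times_{\A^2}U_\tau$. Let $\M$ be the pullback of the bundle in Corollary~\ref{pointstep}. It is special tilting, because $W\to U_\tau$ is flat and affine, and it satisfies (d).

For a step of type (III), use Lemma~\ref{curvestep}.
\end{proof}

\begin{cor}\label{quotient}
Let $G\leq GL(3,\C)$ be finite. Let $n$ be the number of scalar matrices in $G$, and $\bar G$ the image of $G$ in $PGL(3,\C)$. If $G$ has a non-zero invariant of degree $n$, then $\C^3/G$ has a projective resolution with a special tilting bundle. Such an invariant exists whenever $n\geq|\bar G|-1$.
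\end{cor}
\begin{proof}
Let $R_k$ be the space of invariants of degree $kn$. Then $\Spec R=\C^3/G$ has rational singularities, and $\Proj R=\PP^2/\bar G$ is a rational surface. An orbit with non-trivial stabiliser comes from an eigenvector of a non-scalar element of $G$. So the branch curves are images of lines, and Theorem~\ref{exists} applies.

For the last claim, take a free $\bar G$-orbit in $\PP^2$. If $n\geq|\bar G|-1$, restriction of forms of degree $n$ to this orbit is surjective. The target is the regular representation of $\bar G$, so the source contains a non-zero invariant.
\end{proof}

Only finitely many groups $G$ have a given image $\bar G$ and $n<|\bar G|-1$. Up to conjugacy there are finitely many primitive finite subgroups of $PGL(3,\C)$. So the corollary covers all but finitely many conjugacy classes of primitive groups.

\begin{example}
The icosahedral group $A_5\leq SO(3)$ has invariants of degrees $2$ and $15$. Hence the corollary applies to $A_5\times\mu_n$ for every even $n$, and for every $n\geq15$.
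\end{example}

\begin{example}
If $R$ is generated by $R_1$, there are no branch curves. So a normal affine cone over a rational surface has a projective resolution with a tilting bundle exactly when it has rational singularities. The surface may be singular.
\end{example}

\begin{example}
A toric threefold singularity with a fixed point always has a suitable grading. Take a primitive inner normal $m$ to a facet of its cone, and an interior lattice point $\xi$ with $m(\xi)=1$. For the grading by $\xi$ we have $\chi^m\in R_1$, and the branch curves are toric. Thus no condition is needed for abelian groups.
\end{example}

\section{The Reconstruction Algebra and its Moduli Space}
Let $X\to\Spec R$ be a projective resolution with a special tilting bundle $T=\OO_X\oplus T_1$. Put $A=\End_X(T)$ and $M=H^0(X,T)$. Since $T^\vee$ is tilting, $\Phi=\RR\Gamma(T\otimes-)$ is an equivalence from $D^b(\coh X)$ to the bounded derived category of finitely generated left $A$-modules.

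\begin{prop}\label{algebra}
The $R$-module $M$ is torsion-free, and $A\cong\End_R(M)$. The algebra $A$ is a finitely generated module over its centre, which is $R$.
\end{prop}
\begin{proof}
Both $M$ and $A$ are finitely generated and torsion-free, as $X\to\Spec R$ is proper and birational. By global generation, $T$ is the quotient of $M\otimes_R\OO_X$ by its torsion. So every endomorphism of $M$ comes from a unique endomorphism of $T$.

The algebra $A$ is an order in a full matrix algebra over the fraction field of $R$. Its centre therefore lies in that field and is finite over $R$. It equals $R$ by normality.
\end{proof}

Let $e\in A$ be the projection onto $\OO_X$, and let $s$ be the rank of $T_1$. With respect to the idempotents $e$ and $1-e$, fix the dimension vector $(1,s)$ and the stability parameter $\theta=(-s,1)$. A module $N$ of this dimension vector is $\theta$-stable exactly when it is generated by $eN$. Let $\mathfrak{M}_\theta$ be the fine moduli space of such modules \cite{King}. The following argument is that of \cite{BP}; see also \cite{Kar}.

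\begin{thm}\label{moduli}
The bundle $T$ identifies $X$ with a connected component of $\mathfrak{M}_\theta$.
\end{thm}
\begin{proof}
The fibre $T|_x=\Phi(\OO_x)$ is a quotient of $Ae=M$, so it is stable. This defines a morphism $u\colon X\to\mathfrak{M}_\theta$ over $\Spec eAe=\Spec R$, which is proper.

As $\Phi$ is an equivalence, $u$ is injective on points. Its differential is the isomorphism $\Ext^1(\OO_x,\OO_x)\to\Ext^1_A(T|_x,T|_x)$. So $u$ is a closed immersion. Along its image the tangent spaces of $\mathfrak{M}_\theta$ have dimension three. Since $X$ is a smooth threefold, $u$ is also open.
\end{proof}

\section{Homological Considerations}
Reconstruction algebras of surfaces have global dimension two or three \cite{W1,W2}. There is a uniform bound for threefolds too, however many steps the tower has.

\begin{thm}\label{gldim}
$3\leq\operatorname{gldim}A\leq5$.
\end{thm}
\begin{proof}
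The lower bound follows from $\Ext^3(\OO_x,\OO_x)\neq0$.

Let $N=\Phi(F)$ be a finitely generated module. Then $F=T^\vee\otimes^{\LL}_AN$ lies in degrees $\leq0$. The fibres of $X\to\Spec R$ have dimension at most two, so $\Phi(\tau_{\leq-3}F)$ lies in degrees $\leq-1$. The natural map $\tau_{\leq-3}F\to F$ is therefore zero. Hence $F$ lies in degrees $[-2,0]$.

Let $N'=\Phi(F')$ be simple. Then $F'$ has proper support, and Serre duality gives
\[
\Ext^i_A(N,N')\cong\Hom^{3-i}(F',F\otimes\omega_X)^*.
\]
This vanishes for $i\geq6$. Over a module-finite $R$-algebra, projective dimension is detected by extensions into simple modules. So $N$ has projective dimension at most five.
\end{proof}

It remains to show that condition (3) is necessary. The point is that an algebra finite over $R$ has only finitely many simple modules above the vertex of the cone.

\begin{prop}\label{necessary}
In Theorem~\ref{main}, \textnormal{(1)} implies \textnormal{(3)}.
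\end{prop}
\begin{proof}
Let $T$ be a tilting bundle on an equivariant projective resolution $X$. The trace splits $\OO_X$ off $\cEnd(T)$. So $H^{>0}(\OO_X)=0$, and $R$ has rational singularities.

Let $Z\subset X$ be the fibre over the vertex. Tilting identifies the Grothendieck group $G_0(Z)$ of coherent sheaves on $Z$ with that of finite length $\End(T)$-modules supported at the vertex. Hence $G_0(Z)$ is finitely generated.

Let $F_j$ be the components of $X^{\C^*}$, which are smooth and projective. The fibre $Z$ consists of the points having a limit as $t\to\infty$. By \cite{BB} it has a filtration by closed subsets $Z_j$, with $Z_j\setminus Z_{j-1}$ an affine space bundle over $F_j$. The restriction map
\[
G_1(Z_j)\to G_1(Z_j\setminus Z_{j-1})\cong K_1(F_j)
\]
is surjective. Indeed, pull a class back to the closure in $Z_j\times F_j$ of the graph of the bundle projection, and push it forward to $Z_j$. The localisation sequences now show that each $G_0(F_j)$ is a subquotient of $G_0(Z)$. So no $F_j$ is a curve of positive genus.

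Let $C$ be a branch curve, with stabiliser $\mu_q$ where $q>1$. Let $\Gamma\subset X$ be the strict transform of the surface lying over $C$. It is birational to $C\times\PP^1$. It is also a connected component of $X^{\mu_q}$, so it is smooth. Every point of $\Gamma$ has a limit as $t\to0$. Hence a dense open subset of $\Gamma$ is an affine space bundle over a component of $\Gamma^{\C^*}$. That component is one of the $F_j$, and has dimension at most one. Thus $\Gamma$ is rational, and so is $C$.
\end{proof}

This completes the proof of Theorem~\ref{main}. The two conditions in (3) are both needed, as the following example shows.

\begin{example}
Let $C\subset\PP^2$ be an irreducible cubic with at worst a node, and take $D_0=\frac12C$. If $g$ is a local equation of $C$, then $\Spec_{\PP^2}\bigoplus_k\OO(\lfloor kD_0\rfloor)$ has local equation $z^2=yg$. So it has quotient singularities. Its structure sheaf has no higher cohomology, and hence $R$ has rational singularities. Also $R_1=\C$. By Theorem~\ref{main}, an equivariant projective resolution with a tilting bundle exists when $C$ is nodal, and does not exist when $C$ is smooth.
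\end{example}

\end{document}
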